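\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Rem}{Rem}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Err}{Err}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\don}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sd}{\mathbin{\triangle}}
\numberwithin{equation}{section}

\begin{document}
\title{Linear mixing of biased particle systems and surfaces\\ without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
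\maketitle

\begin{abstract}
The mixing of the Metropolis biased card shuffling and of the ASEP on an interval has been analyzed through monotone couplings and exact formulas. We prove that the linear order of the mixing time needs neither. Take a lattice gas on $N$ sites in a constant field, with any bounded finite-range interaction. Every local dynamics that preserves its Gibbs measure, and has bounded rates with the nearest neighbor rates bounded below, mixes in time of order $N$. The dynamics may be non-monotone, non-reversible and inhomogeneous. This covers the Kawasaki dynamics of the Ising chain in gravity at all temperatures. The same result holds for boxed plane partitions at every bias, and it gives linear mixing for local random walks on the Hecke algebra. The proof builds a Lyapunov function from entropy production, using a Hardy inequality and a truncation of the surface by levels.
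\end{abstract}

\section{Introduction}\label{sec:intro}

We study particles that move on $[N]=\{1,\dots,N\}$ under a field pointing to the right. A configuration is a map $\eta:[N]\to\{0,1\}$ with exactly $k$ ones (the particles), where $1\le k\le N-1$. Fix an integer $K\ge1$, which will bound all ranges and strengths. The equilibrium measure is $\pi\propto e^{-H}$, with
\begin{equation}\label{eq:gas}
H(\eta)=-b\sum_{x\in[N]}x\,\eta(x)+\Phi(\eta),\qquad \Phi(\eta)=\sum_{x\in[N]}\Phi_x(\eta).
\end{equation}
Here $b\in[K^{-1},K]$, and each $\Phi_x$ is a function of the sites within distance $K$ of $x$, with $|\Phi_x|\le K$. We call a continuous time Markov chain with rates $r(\eta,\eta')$ a \emph{local dynamics} for $\pi$ if the following hold.
\begin{enumerate}[(1)]
\item The measure $\pi$ is stationary.
\item The rate $r(\eta,\eta')$ is at most $K$, and it vanishes unless the set of sites where $\eta$ and $\eta'$ differ has diameter at most $K$. It is determined by this set and by the values of $\eta$ within distance $K$ of this set.
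\item The rate is at least $K^{-1}$ if $\eta'$ is obtained from $\eta$ by one nearest neighbor jump.
\end{enumerate}
Let $P_t(\eta,\cdot)$ be the law at time $t$ of the chain started from $\eta$.

\begin{theorem}\label{thm:gas}
There are $c,C>0$ depending only on $K$ such that, for every local dynamics and all $t\ge0$,
\[
1-Ce^{Ct-cN}\le\max_\eta\|P_t(\eta,\cdot)-\pi\|_{\TV}\le Ce^{N-ct}.
\]
\end{theorem}

Thus the distance to equilibrium falls from nearly $1$ to nearly $0$ between two fixed multiples of $N$; this is called pre-cutoff. The Asymmetric Simple Exclusion Process (ASEP) is the case with $\Phi=0$, right jumps at rate $1$ and left jumps at rate $q=e^{-b}$. Another example is the Kawasaki dynamics with Metropolis rates $\min\{1,e^{H(\eta)-H(\eta')}\}$ for the Ising interaction $\Phi_x=-\beta\eta(x)\eta(x+1)$, at any $\beta$ and any $b>0$. When $\beta>b$, a particle leaves a cluster in the direction of the field more slowly than it jumps back, and the order of height functions is not preserved.

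Theorem \ref{thm:gas} is the planar case of a result on monotone surfaces. Let $d\in\{2,3\}$ and let $B=\prod_{i=1}^d\{0,\dots,n_i-1\}$ be a box, ordered coordinatewise. Its elements are called \emph{cells}. A \emph{partition} is a set $\lambda\subset B$ such that $u\le v$ and $v\in\lambda$ imply $u\in\lambda$ for $u\in B$. We write $\cY$ for the set of partitions. For $d=3$ these are the boxed plane partitions, or equivalently the lozenge tilings of a hexagon. For $d=2$ they are Young diagrams. With $n_1=k$ and $n_2=N-k$, we identify a particle configuration with the diagram
\begin{equation}\label{eq:bij}
\{(i,j):\text{the $(i+1)$-th particle from the left has more than $j$ holes on its right}\}.
\end{equation}
We consider $\pi\propto e^{-H}$ on $\cY$, where
\[
H(\lambda)=U(\lambda)+\Phi(\lambda),\qquad U(\lambda)=\sum_{u\in\lambda}b_u,\qquad b_u\in[K^{-1},K].
\]
For $d=2$ the interaction $\Phi$ is as in \eqref{eq:gas}, and for $d=3$ we take $\Phi=0$. Distances between cells are in the supremum norm $\|\cdot\|$. A \emph{local dynamics} on $\cY$ is a chain whose rates satisfy:
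\begin{enumerate}[({A}1)]
\item The measure $\pi$ is stationary.
\item We have $r(\lambda,\mu)\le K$, and $r(\lambda,\mu)=0$ unless $\lambda\sd\mu$ has diameter at most $K$. For each $D\subset B$, the rate $r(\lambda,\lambda\sd D)$ depends on $\lambda$ only through the cells within distance $K$ of $D$.
\item We have $r(\lambda,\mu)\ge K^{-1}$ if $|\lambda\sd\mu|=1$.
\end{enumerate}
The \emph{level} of a cell is $\ell(u)=u_1+\dots+u_d$. Let $L(\lambda)$ be the largest level of a cell of $\lambda$, with $L(\emptyset)=-1$. Our main result gives the order of the mixing time from every initial state.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$. There are $c,C>0$ depending only on $K$ such that, for every box, every local dynamics, every $\lambda\in\cY$ and all $t\ge0$,
\[
1-Ce^{Ct-cL(\lambda)}\le\|P_t(\lambda,\cdot)-\pi\|_{\TV}\le Ce^{L(\lambda)-ct}.
\]
\end{theorem}

We also get a result for decks of cards. Fix $q\in(0,1)$. For a permutation $\sigma$ of $[N]$, the \emph{Metropolis update} at $i\in[N-1]$ exchanges $\sigma(i)$ and $\sigma(i+1)$ surely if $\sigma(i)<\sigma(i+1)$, and with probability $q$ otherwise. Consider all words $w=(i_1,\dots,i_m)$ with $m\le K$ whose letters are within distance $K$ of each other. In a \emph{local Hecke shuffle}, each such word has an arbitrary rate $r_w\in[0,K]$, at which the updates at $i_1,\dots,i_m$ are performed in this order. We require $r_w\ge K^{-1}$ when $m=1$. Taking $r_w=\don[m=1]$ gives the Metropolis biased card shuffling.

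\begin{cor}\label{cor:deck}
There are $c,C>0$ depending only on $q$ and $K$ such that, for $N\ge C$, every local Hecke shuffle has worst-case total-variation mixing time (at threshold $1/4$) between $cN$ and $CN$.
\end{cor}

\subsection{Background and related works}

All times below are in the normalization where each local move has a rate of order one.

\medskip\noindent\textbf{Biased shuffling and exclusion.}
The Metropolis shuffle goes back to Diaconis and Ram \cite{DR}. Benjamini, Berger, Hoffman and Mossel \cite{BBHM} showed that it mixes in linear time, as does the ASEP. Labb\'e and Lacoin \cite{LL} proved cutoff for both chains. The cutoff profile was then found to be GUE Tracy--Widom for the ASEP, by Bufetov and Nejjar \cite{BN}, and GOE Tracy--Widom for the shuffle, by Zhang \cite{Zhang}. See \cite{LP} for small biases and \cite{Lacoin} for a survey. Each of these works on total-variation mixing in linear time uses a coupling that preserves the order of height functions. The last two steps also use the exact solvability of the ASEP.

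Both properties are fragile. Monotonicity can be destroyed by an interaction between the particles, as in the driven lattice gases of Katz, Lebowitz and Spohn \cite{KLS}, or by multiplying the rates by a bounded local factor. It is then natural to ask whether even the order of the mixing time survives. Miracle and Streib \cite{MS} allow exclusion rates that depend on the configuration, provided that every individual swap is biased in the same direction. Gheissari, Lee and Vigoda \cite{GLV} treat shuffles in which each pair of cards has its own bias, again with all swaps favoring the sorted order. Theorem \ref{thm:gas} imposes no condition on the direction of individual moves.

\medskip\noindent\textbf{Biased surfaces.}
Greenberg, Randall and Streib \cite{GRS} studied the dynamics that adds or removes one cell at a time. By path coupling with an exponentially weighted metric, they obtained the optimal order for every bias when $d=2$, and for sufficiently strong bias when $d\ge3$. For $d=3$ and every bias, Caputo, Martinelli and Toninelli \cite{CMT} proved a uniform spectral gap and the bound $O(N(\log N)^6)$ for side length $N$. They allow a general floor and ceiling, and they state $O(N)$ as the conjectured order. Theorem \ref{thm:main} contains the bound $O(N)$ for boxes as a special case. Its point, however, is that the rates are arbitrary, so that the couplings of \cite{GRS,CMT} are not available.

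\medskip\noindent\textbf{Comparison methods.}
Results are usually transferred from a tractable chain to a general one by comparing Dirichlet forms, which controls the $L^2(\pi)$ distance. This cannot give Theorem \ref{thm:main}. In a box with all sides of order $N$, the state $\lambda=B$ has $\pi(B)\le e^{-cN^d}$, and the total rate of leaving it is bounded. So $P_t(B,B)\ge e^{-Ct}$, and the $L^2(\pi)$ distance stays large up to a time of order $N^d$. A similar gap between the two distances occurs for kinetically constrained models. For the oriented ones, Chleboun \cite{Chleboun} has recently deduced linear mixing from a positive spectral gap.

\subsection{Our contribution and main tools}

We prove that, for a small $\theta>0$, the function
\begin{equation}\label{eq:V}
V(\lambda)=\sum_{u\in\lambda}b_u\,e^{\theta\ell(u)}
\end{equation}
contracts in expectation over a long but fixed time $T$. Exponential weights of this kind come from \cite{GRS}, where the contraction is checked move by move. For a general local dynamics such a check fails, since the instantaneous drift may point against the field. We obtain the contraction in three steps.

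First we prove a Hardy inequality, which bounds the number of corners of a partition by the Dirichlet form. This is a property of $\pi$ alone. For the ASEP it is in the spirit of the lower bounds for the XXZ Hamiltonian by the number of domain walls (cf.\ \cite{NS}).

Second, we use the decay of relative entropy. This idea is classical for particle systems, going back to Holley \cite{Holley}. We show that the entropy created up to time $T$ is negligible compared with the dissipation. As a result, any large partition loses at least one unit of energy per corner. This does not yet give a linear bound, because it does not say where the loss occurs.

The third step localizes the loss. We apply the second step not to $\lambda$, but to the partition generated by the cells of $\lambda$ at levels $n$ and above, for every $n$. Since the rates are local, this measures the loss of $\lambda$ at those levels, up to an error near level $n$. When we sum over $n$ with exponential weights, the errors acquire a factor $\theta$ and the main terms do not.

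\medskip\noindent\textbf{What is not proved.}
We obtain the order of the mixing time and pre-cutoff, but not cutoff or a limit profile. For decks we treat only the shuffles of Corollary \ref{cor:deck}, whose projections to particle configurations are Markov chains. Shuffles whose rates depend on the order of nearby cards are not covered. The restriction $d\le3$ comes from Lemma \ref{lem:count}, which has no analogue in dimension four.

\subsection*{Notations and terminologies}
The letters $c,C$ denote positive constants that depend only on $K$ and may change from line to line. We write $(\lambda_t)_{t\ge0}$ for the chain started from $\lambda$, and $e_1,\dots,e_d$ for the coordinate vectors. The distance to the empty set is $+\infty$. We often use that $|\ell(u)-\ell(v)|\le3\|u-v\|$.

\subsection*{Organization of the remaining text}
Section \ref{sec:prelim} collects some geometric facts, states the three steps as propositions, and deduces the results above from them. The three propositions are proved in Sections \ref{sec:hardy}, \ref{sec:loss} and \ref{sec:lyap}.

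\section{Preliminaries and main steps}\label{sec:prelim}

\subsection{Corners of partitions}

Let $\Rem(\lambda)$ be the set of maximal elements of $\lambda$, and $\Add(\lambda)$ the set of minimal elements of $B\setminus\lambda$. These are the \emph{removable} and the \emph{addable corners}, and we write $\Cor(\lambda)$ for their union. Every partition has at least one corner, and is determined by its removable corners.

If $\mu\ne\lambda$ are partitions, then $\lambda\sd\mu$ contains a corner of $\lambda$. Indeed, a maximal element of $\lambda\setminus\mu$ is removable, and a minimal element of $\mu\setminus\lambda$ is addable. So by (A2),
\begin{equation}\label{eq:rate}
\sum_{\mu\neq\lambda} r(\lambda,\mu)\le C|\Cor(\lambda)|.
\end{equation}

The next bound is a form of a standard fact on monomial ideals in three variables (see \cite[Chapter 3]{MiSt}). We include a proof.

\begin{lemma}\label{lem:count}
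For every $\lambda\in\cY$ we have $|\Add(\lambda)|\le2|\Rem(\lambda)|+1$.
\end{lemma}
\begin{proof}
A Young diagram is a plane partition with one layer, so we may assume $d=3$. List the removable corners as $v^1,\dots,v^m$, with non-increasing third coordinates. Let $Y_j$ be the union of the planar rectangles $\{0,\dots,v^i_1\}\times\{0,\dots,v^i_2\}$ over $i\le j$, with $Y_0=\emptyset$. Every horizontal layer of $\lambda$ is one of these Young diagrams.

Call a cell of the quadrant \emph{marked} if it is an addable corner of some $Y_j$. The diagram $Y_0$ has one addable corner. An addable corner of $Y_j$ that is not addable for $Y_{j-1}$ must be adjacent to the new rectangle, so it has first coordinate $v^j_1+1$ or second coordinate $v^j_2+1$. A Young diagram has at most one addable corner in each row and in each column. Hence at most $2m+1$ cells are marked.

If $(x,y,z)\in\Add(\lambda)$, then $(x,y)$ is an addable corner of the layer at height $z$, so it is marked. Also $z$ is the number of cells of $\lambda$ above $(x,y)$, so it is determined by $(x,y)$.
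\end{proof}

The second lemma says that moving corners far requires changing many cells.

\begin{lemma}\label{lem:move}
For all $\lambda,\mu\in\cY$,
\begin{equation}\label{eq:move}
\sum_{v\in\Rem(\lambda)}\dist(v,\Cor(\mu))\le d\,|\lambda\sd\mu|.
\end{equation}
Consequently, for every $\rho\ge1$,
\begin{equation}\label{eq:persist}
|\Cor(\lambda)|\le C\rho^3|\Cor(\mu)|+C\rho^{-1}|\lambda\sd\mu|.
\end{equation}
\end{lemma}
\begin{proof}
Take $v\in\Rem(\lambda)$. If $v\notin\mu$, choose $w\in\Add(\mu)$ with $w\le v$, and $i$ with $v_i-w_i=\|v-w\|$. The cells $v-je_i$ for $1\le j\le\|v-w\|$ lie between $w$ and $v$, so they are in $\lambda\setminus\mu$. If $v\in\mu$, choose $w\in\Rem(\mu)$ with $w\ge v$, and $i$ with $w_i-v_i=\|v-w\|$. The cells $v+je_i$ for $1\le j\le\|v-w\|$ are then in $\mu\setminus\lambda$.

In both cases we have assigned to $v$ at least $\dist(v,\Cor(\mu))$ cells of $\lambda\sd\mu$, on an axis-parallel line through $v$. Such a line contains at most one removable corner of $\lambda$. So each cell is assigned at most $d$ times, which gives \eqref{eq:move}.

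At most $(2\rho+1)^d|\Cor(\mu)|$ cells are within distance $\rho$ of $\Cor(\mu)$. By \eqref{eq:move}, at most $d\rho^{-1}|\lambda\sd\mu|$ removable corners of $\lambda$ are farther away. Now \eqref{eq:persist} follows from Lemma \ref{lem:count} and $|\Cor(\mu)|\ge1$.
\end{proof}

For $u\in\lambda$, the \emph{cone} of $u$ in $\lambda$ is
\[
\lambda[u]=\{v\in\lambda:v\ge u\}.
\]
It is the translate by $u$ of a partition. Moreover $\lambda\setminus\lambda[u]$ is a partition, and $u$ is one of its addable corners.

\subsection{Lattice gases as Young diagrams}\label{ssec:gas}

Let $d=2$, and let $\eta_\lambda$ be the configuration that corresponds to $\lambda$ under \eqref{eq:bij}. We say that the cell $(i,j)$ lies on the diagonal $x=N-k+i-j\in[N-1]$. Let $h_\lambda(x)$ be the number of cells of $\lambda$ on this diagonal, with $h_\lambda(0)=h_\lambda(N)=0$. Adding a cell on the diagonal $x$ moves a particle from $x+1$ to $x$. Therefore
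\begin{equation}\label{eq:height}
\eta_\lambda(x)=\don[x>N-k]+h_\lambda(x)-h_\lambda(x-1),
\end{equation}
and the corners of $\lambda$ correspond to the $x\in[N-1]$ with $\eta_\lambda(x)\ne\eta_\lambda(x+1)$.

\begin{lemma}\label{lem:phi}
For $d\in\{2,3\}$, all $\lambda,\mu\in\cY$ and all $u\in\lambda$, we have
\begin{align}
|\Phi(\lambda)-\Phi(\lambda\setminus\lambda[u])|&\le C|\lambda[u]|^{1/2},\label{eq:phi1}\\
|\Phi(\lambda)-\Phi(\mu)|&\le C|\lambda\sd\mu|^{1/2}\big(|\Cor(\lambda)|+|\Cor(\mu)|\big)^{1/2}.\label{eq:phi2}
\end{align}
\end{lemma}
\begin{proof}
Only $d=2$ needs a proof. Let $\Delta=h_\lambda-h_\mu$, and let $M$ be the number of sites where $\eta_\lambda$ and $\eta_\mu$ differ. Then $|\Phi(\lambda)-\Phi(\mu)|\le CM$. By \eqref{eq:height}, $M=\sum_x|\Delta(x)-\Delta(x-1)|$. Also $\sum_x|\Delta(x)|=|\lambda\sd\mu|$, since a partition occupies an initial segment of each diagonal.

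If $\mu=\lambda\setminus\lambda[u]$, then $\Delta$ increases to its maximum $s$ and then decreases, where $s$ is the side of the largest square in $\lambda[u]$. So $M=2s\le2|\lambda[u]|^{1/2}$, which gives \eqref{eq:phi1}.

In general, split $[N]$ into at most $|\Cor(\lambda)|+|\Cor(\mu)|+1$ intervals on which $\eta_\lambda$ and $\eta_\mu$ are both constant. Let $m_1,m_2,\dots$ be the lengths of the intervals on which they differ. The $j$-th of them gives $m_j+1$ consecutive points at which $\Delta$ is linear with slope $\pm1$, and the sum of $|\Delta|$ over these points is at least $m_j^2/4$. Each point is used at most twice, so $\sum_jm_j^2\le8|\lambda\sd\mu|$. As $M=\sum_jm_j$, the Cauchy--Schwarz inequality gives \eqref{eq:phi2}.
\end{proof}

\subsection{The graphical construction}

For each nonempty $D\subset B$ of diameter at most $K$, take an independent Poisson clock of rate $K$, whose rings carry independent uniform marks in $[0,1]$. When the clock of $D$ rings, the current state $\lambda$ is replaced by $\lambda\sd D$ if this is a partition and the mark is less than $r(\lambda,\lambda\sd D)/K$. Whether $\lambda\sd D$ is a partition depends only on the cells within distance $1$ of $D$. So the outcome depends only on the cells within distance $K$ of $D$. We use the same clocks for all initial states. This coupling need not preserve any order.

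A \emph{chain of length $m$ from $(u,t)$} is a sequence of rings, of sets $D_1,\dots,D_m$ at times $t\ge t_1>\dots>t_m$, such that $u\in D_1$ and $\dist(D_j,D_{j+1})\le K$ for $j<m$. Let $Z_t(u)$ be $2K$ times the largest length of such a chain, and $0$ if there is none. The expected number of chains of length $m$ is at most $(C_0t)^m/m!$ for a constant $C_0$. This is at most $\exp(C_0e^{2K}t-2Km)$, so
\begin{equation}\label{eq:Z}
\PP[Z_t(u)\ge s]\le e^{Ct-s}\qquad\text{for all }s,t\ge0.
\end{equation}

\begin{lemma}\label{lem:speed}
Almost surely, the following hold for all $\lambda,\mu\in\cY$, $u\in B$ and $t\ge0$.
\begin{enumerate}[(i)]
\item If $u\in\lambda_t\sd\mu_t$, then $\dist(u,\lambda\sd\mu)\le Z_t(u)$.
\item If $u\in\lambda\sd\lambda_t$, then $\dist(u,\Cor(\lambda))\le Z_t(u)$.
\item If $u\in\lambda\setminus\lambda_t$, then $\|v-u\|\le Z_t(u)$ for every $v\in\lambda[u]$.
\end{enumerate}
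\end{lemma}
\begin{proof}
In a chain of length $m$ from $(u,t)$, every cell within distance $K$ of $D_m$ is within distance $2Km$ of $u$.

For (i), note that a new disagreement can appear at a ring of $D$ only if there is already one within distance $K$ of $D$. Tracing disagreements back to time $0$ produces a chain that ends within distance $K$ of $\lambda\sd\mu$, unless $u\in\lambda\sd\mu$ already.

For (ii), start with a ring that changed the state of $u$, and call its set $D_1$. If some cell within distance $K$ of $D_1$ was changed at an earlier ring, pass to that ring, and repeat. The procedure stops at a set $D_m$ near which nothing had changed before. Then $\lambda\sd D_m$ is a partition, so $D_m$ contains a corner of $\lambda$.

For (iii), take an increasing nearest neighbor path from $u$ to $v$. When a cell of this path is absent from a partition, so are all later cells of the path. So all its cells are removed by time $t$, and their first removal times are non-increasing along the path. The distinct rings at which these removals happen form a chain whose last set contains $v$.
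\end{proof}

\subsection{Proof of the main results}

We now state the three steps. For $f:\cY\to\R$, let
\[
\cE(f)=\sum_{\lambda\in\cY}\ \sum_{w\in\Rem(\lambda)}\pi(\lambda)\big(f(\lambda)-f(\lambda\setminus\{w\})\big)^2.
\]

\begin{prop}\label{prop:hardy}
There are constants $G,C$ depending only on $K$ such that, for all $f:\cY\to\R$,
\[
\sum_\lambda\pi(\lambda)f(\lambda)^2|\Cor(\lambda)|\le C\cE(f)+C\sum_{\lambda:\,|\lambda|<G}\pi(\lambda)f(\lambda)^2.
\]
\end{prop}

\begin{prop}\label{prop:loss}
There are constants $T,m_0\ge1$ depending only on $K$ such that
\[
U(\lambda)-\E[U(\lambda_T)]\ge|\Cor(\lambda)|\qquad\text{whenever }|\lambda|\ge m_0.
\]
\end{prop}

\begin{prop}\label{prop:lyap}
Let $T$ be as in Proposition \ref{prop:loss}. There are constants $\theta,\delta\in(0,1/2)$ and $A\ge1$ depending only on $K$ such that the function \eqref{eq:V} satisfies
\[
\E[V(\lambda_T)]\le(1-\delta)V(\lambda)+A\qquad\text{for all }\lambda\in\cY.
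\]
\end{prop}

Averaging the last inequality against $\pi$ gives $\pi(V)\le A/\delta$. We also need Harris' theorem, in the following quantitative form from \cite{HM}. Let $Q$ be a Markov kernel on a finite set with stationary measure $\pi$, and let $V\ge0$ satisfy $QV\le(1-\delta)V+A$. Suppose that there are a state $o$ and $\alpha>0$ with $Q(x,o)\ge\alpha$ whenever $V(x)\le4A/\delta$. Then
\begin{equation}\label{eq:harris}
\|Q^m(x,\cdot)-\pi\|_{\TV}\le C_*(1+V(x))e^{-c_*m}\qquad\text{for all $x$ and all $m\ge0$},
\end{equation}
where $c_*,C_*>0$ depend only on $\delta$, $A$ and $\alpha$.

\begin{proof}[Proof of Theorem \ref{thm:main}: upper bound]
Take $Q=P_T$ and $o=\emptyset$. If $V(\lambda)\le4A/\delta$, then $|\lambda|\le4KA/\delta$. Fix an order in which the cells of $\lambda$ can be removed one at a time. By (A3), each of these moves has rate at least $K^{-1}$. By \eqref{eq:rate}, the total rate of leaving each intermediate state is at most $C$. So with probability at least $c$, the chain makes exactly these moves during $[0,T]$, and $P_T(\lambda,\emptyset)\ge c$.

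Thus \eqref{eq:harris} applies. For every $\lambda$ we have
\begin{equation}\label{eq:Vbd}
1+V(\lambda)\le1+K(L(\lambda)+1)^3e^{\theta L(\lambda)}\le Ce^{L(\lambda)}.
\end{equation}
The bound follows for $t\in T\Z_{\ge0}$, and then for all $t$, because the distance to $\pi$ is non-increasing in time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}: lower bound]
We may assume $\lambda\ne\emptyset$. Write $L=L(\lambda)$, take $v\in\lambda$ of level $L$, and take $u\le v$ of level $\lfloor L/2\rfloor$. Then $\|v-u\|\ge L/6$. By Lemma \ref{lem:speed}(iii) and \eqref{eq:Z},
\[
\PP[u\notin\lambda_t]\le e^{Ct-L/6}.
\]
On the other hand, Markov's inequality gives $\pi(\{\mu:u\in\mu\})\le Ke^{-\theta\ell(u)}\pi(V)\le Ce^{-\theta L/2}$. The event that $u$ is present therefore separates the two measures as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gas}]
We use the identification of Section \ref{ssec:gas}. The field term in \eqref{eq:gas} equals $b|\lambda|$ up to an additive constant. The sites of $[N]$ correspond to the $N$ steps of the lattice path that bounds $\lambda$, and a nearest neighbor jump changes one cell. Suppose that two configurations differ only within $K+1$ consecutive sites. Then their paths differ only along these steps, so the set $D$ of cells between the paths has diameter at most $K$. The steps within distance $K$ of these sites can be read from the cells within distance $2K+2$ of $D$. So (A1)--(A3) hold with $2K+2$ in place of $K$. It remains to apply Theorem \ref{thm:main}, noting that $\max_\lambda L(\lambda)=N-2$.
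\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:deck}]
Here constants may also depend on $q$. Let $\kappa(\sigma)$ be the number of pairs $x<y$ with $\sigma(x)<\sigma(y)$. Each Metropolis update preserves the Mallows measure $\mathcal M\propto q^{\kappa}$, and $\mathcal M(\sigma)\ge q^{\kappa(\sigma)}(1-q)^N$.

For $k\in[N-1]$, consider the configuration $x\mapsto\don[\sigma_t(x)\le k]$, and let $\lambda^k_t$ be its diagram. An update acts on this configuration by turning $10$ into $01$ surely, and $01$ into $10$ with probability $q$. So the projection is a Markov chain. It is a local dynamics for the measure proportional to $q^{|\lambda|}$, with a constant depending only on $q$ and $K$. A projection cannot increase the total-variation distance, so the lower bound follows from Theorem \ref{thm:gas}.

For the upper bound, iterate Proposition \ref{prop:lyap} and use \eqref{eq:Vbd}. We find a time $t\le CN$ such that $\E|\lambda_t^k|\le C\,\E[V(\lambda^k_t)]\le C$, for all $k$ and every initial deck. A pair $x<y$ counted by $\kappa(\sigma_t)$ is counted by $|\lambda^k_t|$ for $k=\sigma_t(x)$. Hence $\E[\kappa(\sigma_t)]\le CN$, and with probability at least $7/8$ we have $\mathcal M(\sigma_t)\ge e^{-CN}$.

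The Dirichlet form of the shuffle is at least $K^{-1}$ times that of the Metropolis biased card shuffling, whose spectral gap is at least $(1-\sqrt q)^2$ by \cite{LL}. So the $L^2(\mathcal M)$ distance decays at a rate $c$; this does not need reversibility. From any deck $\sigma$, the total-variation distance after time $s$ is thus at most $e^{-cs}\mathcal M(\sigma)^{-1/2}$. If $\mathcal M(\sigma)\ge e^{-CN}$, this is at most $1/8$ for some $s$ of order $N$.
\end{proof}

\section{A Hardy inequality: removing cones}\label{sec:hardy}

In this section we prove Proposition \ref{prop:hardy}. Removing one cell need not increase $\pi$ by much, and may even decrease it. We remove cones of about $G$ cells instead, where $G\ge2$ is a large integer to be chosen. Constants that depend on $G$ are written $C_G$.

For $\lambda\in\cY$, define
\[
\lambda^\circ=\{u\in\lambda:|\lambda[u]|\ge G\},\qquad I(\lambda)=|\Rem(\lambda^\circ)|,\qquad I^+(\lambda)=\max\{I(\lambda),1\}.
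\]
Cones shrink as $u$ increases, so $\lambda^\circ$ is a partition. It is empty exactly when $|\lambda|<G$. Therefore
\begin{equation}\label{eq:Iplus}
I^+(\lambda)=I(\lambda)+\don[|\lambda|<G].
\end{equation}

\begin{lemma}\label{lem:erode}
For every $u\in\Rem(\lambda^\circ)$ we have $G\le|\lambda[u]|\le3G$. Moreover $|\Cor(\lambda)|\le10G\,I^+(\lambda)$.
\end{lemma}
\begin{proof}
The cone $\lambda[u]$ is the union of $\{u\}$ and of the cones $\lambda[u+e_i]$ with $u+e_i\in\lambda$. If $u$ is maximal in $\lambda^\circ$, each of these has fewer than $G$ cells. This gives the first claim.

Let $v\in\Rem(\lambda)$. Its cone has one cell, so $v\notin\lambda^\circ$, and there is $w\in\Add(\lambda^\circ)$ with $w\le v$. Then $w\in\lambda\setminus\lambda^\circ$, so the cone $\lambda[w]$ has fewer than $G$ cells, and it contains $v$. By Lemma \ref{lem:count} applied to $\lambda^\circ$,
\[
|\Rem(\lambda)|\le G|\Add(\lambda^\circ)|\le G(2I(\lambda)+1).
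\]
By Lemma \ref{lem:count} applied to $\lambda$, we get $|\Cor(\lambda)|\le3G(2I(\lambda)+1)+1\le10G\,I^+(\lambda)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hardy}]
Let $\sum^*$ denote a sum over the pairs $(\lambda,u)$ with $u\in\Rem(\lambda^\circ)$, and write $\lambda^u=\lambda\setminus\lambda[u]$. Then
\begin{equation}\label{eq:split}
\sum_\lambda\pi(\lambda)f(\lambda)^2I(\lambda)\le2\sum\nolimits^*\pi(\lambda)\big(f(\lambda)-f(\lambda^u)\big)^2+2\sum\nolimits^*\pi(\lambda)f(\lambda^u)^2.
\end{equation}

Consider the first sum on the right. For each pair $(\lambda,u)$, fix a path from $\lambda$ to $\lambda^u$ that removes one corner at a time. It has at most $3G$ steps. Each step changes $H$ by at most $C$, so $\pi(\lambda)\le C_G\,\pi(\nu)$ for every $\nu$ on the path. If the path contains the step from $\nu$ to $\nu\setminus\{w\}$, then $u$ and all cells of $\lambda\setminus\nu$ are within distance $3G$ of $w$. So each step is used by at most $C_G$ pairs. By the Cauchy--Schwarz inequality along the paths, the first sum is at most $C_G\cE(f)$.

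Now consider the second sum. The pair $(\lambda,u)$ is determined by three objects: the partition $\mu=\lambda^u$, the corner $u\in\Add(\mu)$, and the shape $\lambda[u]-u$. The shape is a partition with $g\ge G$ cells. There are at most $e^{Cg^{2/3}}$ such partitions, as one sees by evaluating MacMahon's generating function $\prod_{j\ge1}(1-z^j)^{-j}$ at $z=\exp(-g^{-1/3})$. By \eqref{eq:phi1} we have $\pi(\lambda)\le\pi(\mu)\exp(-g/K+Cg^{1/2})$. Hence the second sum is at most
\[
\varepsilon(G)\sum_\mu\pi(\mu)f(\mu)^2|\Add(\mu)|,\qquad\text{where }\ \varepsilon(G)=\sum_{g\ge G}e^{-g/K+Cg^{2/3}}.
\]

Fix $G$ so large that $20G\varepsilon(G)\le1/2$. By Lemma \ref{lem:erode}, the inequality \eqref{eq:split} becomes
\[
\sum_\lambda\pi(\lambda)f(\lambda)^2I(\lambda)\le C_G\cE(f)+\frac12\sum_\lambda\pi(\lambda)f(\lambda)^2I^+(\lambda).
\]
Using \eqref{eq:Iplus} we get
\[
\frac12\sum_\lambda\pi(\lambda)f(\lambda)^2I^+(\lambda)\le C_G\cE(f)+\sum_{\lambda:\,|\lambda|<G}\pi(\lambda)f(\lambda)^2.
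\]
One more application of Lemma \ref{lem:erode} finishes the proof.
\end{proof}

\section{Loss of energy: entropy production}\label{sec:loss}

In this section we prove Proposition \ref{prop:loss}. We take $T\ge3$, to be chosen at the end, and the constants $c,C$ here do not depend on $T$. Fix the initial state $\lambda$. All quantities will be compared with the total activity
\[
J=\int_0^T\E|\Cor(\lambda_t)|\,dt.
\]
Each move changes a bounded number of cells. So \eqref{eq:rate} gives
\begin{equation}\label{eq:diff}
\E|\lambda_s\sd\lambda_t|\le CJ\qquad\text{for all }s,t\in[0,T].
\end{equation}
Let $S$ be the Shannon entropy of $\lambda_T$.

\begin{lemma}\label{lem:small}
We have
\begin{align}
\E|\Cor(\lambda_s)|&\le CT^{-1/4}J\qquad\text{for all }s\in[0,T],\label{eq:corsmall}\\
\E|\Phi(\lambda)-\Phi(\lambda_T)|&\le CT^{-1/8}J,\label{eq:phismall}\\
S&\le CT^{-1/4}\log(T)\,J.\label{eq:Ssmall}
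\end{align}
\end{lemma}
\begin{proof}
Apply \eqref{eq:persist} to the pair $(\lambda_s,\lambda_t)$ with $\rho=T^{1/4}$. Take expectations, use \eqref{eq:diff}, and average over $t\in[0,T]$. This gives
\[
\E|\Cor(\lambda_s)|\le CT^{3/4}\cdot T^{-1}J+CT^{-1/4}J,
\]
which is \eqref{eq:corsmall}. The bound \eqref{eq:phismall} follows from \eqref{eq:phi2}, the Cauchy--Schwarz inequality, \eqref{eq:diff} and \eqref{eq:corsmall}.

For \eqref{eq:Ssmall}, let $p_u=\PP[u\in\Rem(\lambda_T)]$. The partition $\lambda_T$ is determined by $\Rem(\lambda_T)$, so $S$ is at most the sum of the entropies of Bernoulli variables with means $p_u$. For any $\gamma>0$, a Bernoulli variable with mean $p$ has entropy at most
\[
p\log(1/p)+p\le p\log(1/\gamma)+p+\gamma.
\]
For the cell $u$ we choose $\gamma_u=T^{-d}\exp(-\dist(u,\Cor(\lambda))/T)$. Then $\sum_u\gamma_u\le C|\Cor(\lambda)|$, and we obtain
\[
S\le(1+d\log T)\,\E|\Rem(\lambda_T)|+\frac1T\,\E\Big[\sum_{u\in\Rem(\lambda_T)}\dist(u,\Cor(\lambda))\Big]+C|\Cor(\lambda)|.
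\]
The first and the last terms are bounded using \eqref{eq:corsmall}. The middle term is at most $CJ/T$, by \eqref{eq:move} and \eqref{eq:diff}.
\end{proof}

\begin{lemma}\label{lem:diss}
If $|\lambda|\ge G+T^2$, then $H(\lambda)-\E[H(\lambda_T)]+S\ge(c-CT^{-1})J$.
\end{lemma}
\begin{proof}
Let $f_t$ be the density of the law of $\lambda_t$ with respect to $\pi$. It is positive for $t>0$, since the chain is irreducible by (A3). The relative entropy $F(t)=\sum_\mu\pi(\mu)f_t(\mu)\log f_t(\mu)$ is continuous on $[0,T]$. As $\pi\propto e^{-H}$, we have
\[
F(0)-F(T)=H(\lambda)-\E[H(\lambda_T)]+S.
\]
By (A1), $\sum_{\mu\ne\nu}\pi(\mu)r(\mu,\nu)(f_t(\nu)-f_t(\mu))=0$. So for $t>0$,
\[
-F'(t)=\sum_{\mu\ne\nu}\pi(\mu)r(\mu,\nu)\Big(f_t(\mu)\log\frac{f_t(\mu)}{f_t(\nu)}-f_t(\mu)+f_t(\nu)\Big).
\]
For $x,y>0$ we have $x\log(x/y)-x+y\ge(\sqrt x-\sqrt y)^2$. Together with (A3) and Proposition \ref{prop:hardy}, this gives
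\[
-F'(t)\ge K^{-1}\cE\big(\sqrt{f_t}\big)\ge c\,\E|\Cor(\lambda_t)|-C\,\PP[|\lambda_t|<G].
\]
If $|\lambda_t|<G$, then $|\lambda\sd\lambda_t|\ge T^2$. By \eqref{eq:diff}, this has probability at most $CT^{-2}J$. Integrating over $t\in(0,T]$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loss}]
Suppose that $|\lambda|\ge G+T^2$. Since $U=H-\Phi$, Lemmas \ref{lem:small} and \ref{lem:diss} give
\[
U(\lambda)-\E[U(\lambda_T)]-|\Cor(\lambda)|\ge\big(c-CT^{-1}-CT^{-1/4}\log T-CT^{-1/8}-CT^{-1/4}\big)J.
\]
We fix $T$ so large that the coefficient of $J$ is positive, and set $m_0=G+T^2$.
\end{proof}

\section{The Lyapunov function: truncation by levels}\label{sec:lyap}

In this section we prove Proposition \ref{prop:lyap}. From now on $T$ and $m_0$ are the constants of Proposition \ref{prop:loss}, so $C$ may depend on them. It will not depend on $\theta$.

For a cell $u$, a partition $\lambda$ and $n\in\Z$, define
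\[
\psi_u(\lambda)=\don[u\in\lambda]-\PP[u\in\lambda_T],\qquad\Gamma(\lambda)=\sum_{u\in B}b_u\psi_u(\lambda),\qquad\Gamma_n(\lambda)=\sum_{u:\,\ell(u)\ge n}b_u\psi_u(\lambda).
\]
Thus $\Gamma(\lambda)=U(\lambda)-\E[U(\lambda_T)]$ is the expected loss of energy, and $\Gamma_n(\lambda)$ is the part of this loss at levels $n$ and above. The three parts of Lemma \ref{lem:speed}, together with \eqref{eq:Z}, give
\begin{align}
|\psi_u(\lambda)-\psi_u(\mu)|&\le Ce^{-\dist(u,\lambda\sd\mu)},\label{eq:psi1}\\
|\psi_u(\lambda)|&\le Ce^{-\dist(u,\Cor(\lambda))},\label{eq:psi2}\\
\psi_u(\lambda)&\le Ce^{-\dist(u,\Rem(\lambda))}.\label{eq:psi3}
\end{align}
The last bound is one-sided. To see it, note that $\psi_u(\lambda)\le0$ if $u\notin\lambda$, while if $u\in\lambda$ the cone $\lambda[u]$ contains a removable corner.

The \emph{truncation} of $\lambda$ at level $n$ is the partition
\[
\lambda^{(n)}=\{u\in B:u\le v\text{ for some }v\in\lambda\text{ with }\ell(v)\ge n\}.
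\]
It is contained in $\lambda$, and it agrees with $\lambda$ at all levels $\ge n$. Its removable corners are those of $\lambda$ that have level at least $n$. We compare the two partitions with the error term
\[
\Err_n(\lambda)=\sum_{u\in B}\exp\Big(-\frac{|\ell(u)-n|+\dist(u,\Cor(\lambda))}{8}\Big).
\]

\begin{lemma}\label{lem:trunc}
For all $\lambda\in\cY$ and $n\in\Z$,
\[
\Gamma_n(\lambda)\ge\don[n\le L(\lambda)]\,\Gamma(\lambda^{(n)})-C\Err_n(\lambda).
\]
\end{lemma}
\begin{proof}
For a cell $u$, write $s=|\ell(u)-n|$ and $\rho=\dist(u,\Cor(\lambda))$.

Suppose first that $n>L(\lambda)$. Then every corner of $\lambda$ has level at most $n$. So if $\ell(u)\ge n$ we have $s\le3\rho$, and \eqref{eq:psi2} gives $|\psi_u(\lambda)|\le Ce^{-(s+\rho)/8}$. Summing over these $u$ proves the claim.

Now let $n\le L(\lambda)$ and $\mu=\lambda^{(n)}$. We have
\begin{equation}\label{eq:two}
\Gamma(\mu)-\Gamma_n(\lambda)=\sum_{\ell(u)<n}b_u\psi_u(\mu)+\sum_{\ell(u)\ge n}b_u\big(\psi_u(\mu)-\psi_u(\lambda)\big).
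\end{equation}
It suffices to bound each summand from above by $Ce^{-(s+\rho)/8}$.

Let $\ell(u)<n$. The removable corners of $\mu$ are corners of $\lambda$ and have level at least $n$. So $\dist(u,\Rem(\mu))\ge\max\{\rho,s/3\}$, and the bound follows from \eqref{eq:psi3}.

Let $\ell(u)\ge n$. We claim that
\begin{equation}\label{eq:newcorners}
\dist(u,\Cor(\mu))\ge\rho/4.
\end{equation}
Take $w\in\Cor(\mu)$. If $w\in\Rem(\mu)$, or if $w\in\Add(\mu)$ and $w\notin\lambda$, then $w$ is a corner of $\lambda$, and $\|u-w\|\ge\rho$. Otherwise $w\in\lambda\setminus\mu$. Choose $v\in\Rem(\lambda)$ with $v\ge w$. As $w\notin\mu$, we have $\ell(v)<n\le\ell(u)$. Therefore
\[
\|v-w\|\le\ell(v)-\ell(w)\le\ell(u)-\ell(w)\le3\|u-w\|,
\]
and so $\rho\le\|u-v\|\le4\|u-w\|$. This proves \eqref{eq:newcorners}.

By \eqref{eq:psi2} and \eqref{eq:newcorners}, we have $|\psi_u(\mu)-\psi_u(\lambda)|\le Ce^{-\rho/4}$. All cells of $\lambda\sd\mu$ have level less than $n$, so \eqref{eq:psi1} bounds the same quantity by $Ce^{-s/3}$. The smaller of these two bounds is at most $Ce^{-(s+\rho)/8}$.
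\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lyap}]
Let $0<\theta\le1/48$, and put
\[
a_n=(1-e^{-\theta})e^{\theta n}\quad(n\in\Z),\qquad W=\sum_{w\in\Cor(\lambda)}e^{\theta\ell(w)}.
\]
Since $\sum_{n\le m}a_n=e^{\theta m}$, Lemma \ref{lem:trunc} gives
\begin{equation}\label{eq:layer}
V(\lambda)-\E[V(\lambda_T)]=\sum_{n\in\Z}a_n\Gamma_n(\lambda)\ge\sum_{n\le L(\lambda)}a_n\Gamma(\lambda^{(n)})-C\sum_{n\in\Z}a_n\Err_n(\lambda).
\end{equation}

We first bound the errors. For each cell $u$ we have $\sum_na_ne^{-|\ell(u)-n|/8}\le C\theta e^{\theta\ell(u)}$. Hence
\begin{equation}\label{eq:errsum}
\sum_{n\in\Z}a_n\Err_n(\lambda)\le C\theta\sum_{w\in\Cor(\lambda)}e^{\theta\ell(w)}\sum_{u\in B}e^{(3\theta-1/8)\|u-w\|}\le C\theta W.
\end{equation}

We turn to the main terms. If $m_0\le n\le L(\lambda)$, then $\lambda^{(n)}$ contains a cell of level at least $n$, so it has more than $m_0$ cells. In this case Proposition \ref{prop:loss} gives $\Gamma(\lambda^{(n)})\ge|\Cor(\lambda^{(n)})|$. A partition $\mu$ with fewer than $m_0$ cells has $|\Cor(\mu)|\le C$, and then $|\Gamma(\mu)|\le C$ by \eqref{eq:psi2}. So for every $n\le L(\lambda)$,
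\[
\Gamma(\lambda^{(n)})\ge|\Cor(\lambda^{(n)})|-C\,\don[n<m_0].
\]
Let $w\in\Cor(\lambda)$ and $n\le\ell(w)-1$, which implies $n\le L(\lambda)$. Whether $w$ is a corner depends only on $w$ and its nearest neighbors. These cells all have level at least $n$, where $\lambda^{(n)}$ agrees with $\lambda$. So $w\in\Cor(\lambda^{(n)})$. It follows that
\begin{equation}\label{eq:mainsum}
\sum_{n\le L(\lambda)}a_n\Gamma(\lambda^{(n)})\ge\sum_{w\in\Cor(\lambda)}\ \sum_{n\le\ell(w)-1}a_n-Ce^{\theta m_0}\ge e^{-\theta}W-C.
\end{equation}

Combining \eqref{eq:layer}, \eqref{eq:errsum} and \eqref{eq:mainsum}, we get
\[
V(\lambda)-\E[V(\lambda_T)]\ge(e^{-\theta}-C\theta)W-C.
\]
We fix $\theta$ so small that $e^{-\theta}-C\theta\ge1/2$. Finally, every cell of $\lambda$ lies below a removable corner, so
\[
V(\lambda)\le K\sum_{w\in\Rem(\lambda)}\ \sum_{u\le w}e^{\theta\ell(u)}\le K(1-e^{-\theta})^{-3}\,W.
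\]
The proposition follows with $\delta=(1-e^{-\theta})^3/(2K)$.
\end{proof}

\end{document}
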